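\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\theoremstyle{plain}
\newtheorem{extthm}{Theorem}
\renewcommand{\theextthm}{\Alph{extthm}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Hellinger integral and the dichotomy problem for Riesz products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hellinger integral of any two Riesz products with the same frequencies, and deduce necessary and sufficient conditions for singularity and for absolute continuity. We prove that the two measures are either equivalent or singular when the ratios of the frequencies grow at least like a power of $n$. For every slower rate we construct Riesz products which are equivalent on one half of the circle and singular on the other.
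\end{abstract}

\maketitle

\subsection*{Introduction}

The subject of this article is the Lebesgue decomposition of one Riesz product with respect to another. Write $\TT=\mathbb{R}/\ZZ$ and $e(x)=e^{2\pi ix}$. Given positive integers with $\lambda_{n+1}\geq3\lambda_n$ and complex numbers with $|a_n|\leq1$, the \textit{Riesz product} $\mu_a$ is the weak limit of the probability measures
\[
\prod_{n=1}^N\bigl(1+\Re a_ne(\lambda_nx)\bigr)\,dx .
\]
If the characters $e(\lambda_nx)$ were independent, Kakutani's theorem \cite{Kak} would say that $\mu_a$ and $\mu_b$ are equivalent or singular according as the series
\begin{equation}\tag{K}\label{eq:K}
\sum_{n=1}^\infty\int_\TT\Bigl(\sqrt{1+\Re a_ne(\theta)}-\sqrt{1+\Re b_ne(\theta)}\Bigr)^2d\theta
\end{equation}
converges or diverges. They are not independent, and this raises two classical questions. Are two Riesz products with the same frequencies always either equivalent or singular? What is the exact condition for each alternative?

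Zygmund answered both when $b=0$, see \cite[Ch.~V]{Zyg}. Brown and Moran \cite{BM} and Peyri\`ere \cite{Pey} proved that $\sum|a_n-b_n|^2=\infty$ implies singularity, and that the converse holds when the coefficients stay away from the unit circle. Wider sufficient conditions for equivalence were found by Ritter \cite{Rit} and by Kilmer and Saeki \cite{KS}. Parreau \cite{Par} treated the case $|a_n|=|b_n|$. Zero-one laws are available through ergodicity when each frequency divides the next (Brown \cite{Br}) or when $\sum(\lambda_n/\lambda_{n+1})^2<\infty$ \cite{Par}. If $a_n$ and $b_n$ are rotated by independent random phases, then \eqref{eq:K} is almost surely the right criterion, see \cite{KS} and Fan \cite{Fan}. To the best of our knowledge both questions have remained open in general.

We follow the approach of Kosloff \cite{Kos}, who obtained a dichotomy for non-singular Bernoulli shifts by estimating Hellinger integrals. For product measures the Hellinger integral is an infinite product. In the first part we show that for Riesz products it is the \textit{integral} of an infinite product against a third Riesz product, the one with coefficients $(a_n+b_n)/2$. This answers the second question for all frequencies and all coefficients (Theorem \ref{thm:formula}).

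The remaining parts answer the first question negatively and find the exact rate of growth at which the answer changes (Corollary \ref{cor:threshold}). If $\sum(\lambda_n/\lambda_{n+1})^s<\infty$ for some $s$, then the dichotomy holds and an explicit numerical series decides it (Theorem \ref{thm:dichotomy}). At every slower rate there are Riesz products which are singular on one prescribed open set and equivalent on another (Theorem \ref{thm:example}). Finally, \eqref{eq:K} is the right criterion if $\sum(\lambda_n/\lambda_{n+1})^3<\infty$, and this condition is best possible. We do not describe arithmetically the individual slowly growing sequences for which the dichotomy holds.

The counterexample is built by induction from long runs of small perturbations, like the product measures of Hamachi \cite{Ham} and Kosloff \cite{Kos}. It uses frequencies that are almost multiples of one another. Near resonances of this kind are also behind the non-ergodic Riesz products of \cite{Par}.

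\subsection*{Preliminaries:}

The letters $C$ and $c$ denote positive constants. An integral with no measure indicated is taken with respect to Lebesgue measure on $\TT$. A \textit{polynomial} means a trigonometric polynomial.

For a Riesz product $\tau$, let $\tau^{>N}$ be the Riesz product obtained by deleting its first $N$ factors. Since $\lambda_1+\dots+\lambda_N<\lambda_{N+1}/2$, the measure $\tau^{>N}$ has no Fourier coefficients in $0<|\xi|<\lambda_{N+1}$. Thus for a polynomial $G$,
\begin{equation}\label{eq:gap}
\int G\,d\tau^{>N}=\int G\qquad\text{if }\deg G<\lambda_{N+1}.
\end{equation}
In particular, if $\tau_N$ is a Riesz product with the same first $N$ coefficients as $\tau$, then $\tau_N\to\tau$ weakly. Riesz products have no atoms \cite[Ch.~V]{Zyg}. They also have full support, because $\tau^{>N}$ tends weakly to Lebesgue measure and the first $N$ factors have finitely many zeros.

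We need two facts from approximation theory. The first is Jackson's theorem \cite[Ch.~III]{Zyg}. The second is due to Freud \cite{Fr} and Ganelius \cite{Ga}.

\begin{extthm}\label{ext:approx}
Let $F$ be a real function on $\TT$.

(i) If $F$ is $L$-Lipschitz and $K\geq0$ is an integer, then there is a polynomial $U$ of degree at most $K$ with $F\leq U\leq F+CL/(K+1)$.

(ii) If $F$ is $C^2$, $F''$ has total variation $V$ and $K\geq1$ is an integer, then there are polynomials $U^-\leq F\leq U^+$ of degree at most $K$ with $\int(U^+-U^-)\leq CVK^{-3}$.
\end{extthm}

\subsection*{The Hellinger integral and the midpoint product}

\begin{defn*}
For finite measures $\mu,\nu$ on $\TT$ put
\[
\sqrt{\mu\nu}=\sqrt{\frac{d\mu}{dm}\cdot\frac{d\nu}{dm}}\;m,\qquad m=\mu+\nu .
\]
The total mass $\rho(\mu,\nu)$ of this measure is the \textit{Hellinger integral}.
\end{defn*}

The restrictions of $\mu$ and $\nu$ to a set $A$ are singular if and only if $\sqrt{\mu\nu}(A)=0$. For probability measures, $\rho(\mu,\nu_N)\to1$ if and only if $\nu_N\to\mu$ in norm. For continuous $\varphi\geq0$ we have the standard formula
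\begin{equation}\label{eq:var}
\int\varphi\,d\sqrt{\mu\nu}=\inf_g\frac12\Bigl(\int\varphi g\,d\mu+\int\varphi g^{-1}\,d\nu\Bigr),
\end{equation}
where $g$ runs over the positive continuous functions. Hence the left side is upper semicontinuous under weak convergence of the pair $(\mu,\nu)$.

From now on $\mu=\mu_a$, $\nu=\mu_b$, and $\sigma=\mu_{(a+b)/2}$ is the \textit{midpoint product}. Their $n$-th factors are $p_n$, $q_n$ and $r_n=(p_n+q_n)/2$. Their partial products are $P_N$, $Q_N$ and $R_N$. Set
\[
W_n=\Bigl(\frac{p_n-q_n}{p_n+q_n}\Bigr)^2,\qquad f_n=r_nW_n,\qquad D_N=\prod_{n\leq N}\sqrt{1-W_n},\qquad D=\lim_ND_N,
\]
with $W_n=0$ if $a_n=b_n$. If $a_n\neq b_n$ then $|a_n+b_n|<2$, so $r_n>0$. Hence $W_n$ is continuous and takes values in $[0,1]$. Moreover
\begin{equation}\label{eq:basic}
\sqrt{p_nq_n}=r_n\sqrt{1-W_n},\qquad f_n\leq(\sqrt{p_n}-\sqrt{q_n})^2\leq2f_n .
\end{equation}
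So \eqref{eq:K} converges if and only if $\sum\int f_n<\infty$. Define $F_n$ by $f_n(x)=F_n(\lambda_nx)$.

\begin{prop}\label{prop:smooth}
The Lipschitz constant of $F_n$ and the total variation of $F_n''$ are bounded by an absolute constant.
\end{prop}

\begin{proof}
Assume $a_n\neq b_n$, and regard $p=p_n$, $q=q_n$, $r=r_n$ as functions of $\theta=\lambda_nx$. Then $F_n=u^2/r$, where $u=(p-q)/2$ and $|u|\leq r$. Since $|p'|\leq C\sqrt p$ and $|q'|\leq C\sqrt q$, we have $|u'|,|r'|\leq C\sqrt r$. Also $|u''|,|r''|\leq C$. Therefore every term in
\[
F_n'=\frac{2uu'}r-\frac{u^2r'}{r^2},\qquad
F_n''=\frac{2u'^2+2uu''}{r}-\frac{4uu'r'+u^2r''}{r^2}+\frac{2u^2r'^2}{r^3}
\]
is bounded. The function $F_n'''$ is a quotient of polynomials of bounded degree, so $F_n''$ has a bounded number of intervals of monotonicity.
\end{proof}

\section{The Hellinger integral of two Riesz products}

Put $\nu_N=P_N\nu^{>N}$ and $\sigma_N=P_N\sigma^{>N}$. These are Riesz products, and $\sigma_N$ is the midpoint product of $\mu$ and $\nu_N$. Since there are no atoms, $\nu_N$ is equivalent to $\nu$.

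\begin{thm}\label{thm:formula}
For any two Riesz products with the same frequencies,
\[
\sqrt{\mu\nu}=D\,\sigma,\qquad\text{and so}\qquad
\rho(\mu,\nu)=\int\prod_{n=1}^\infty\frac{2\sqrt{p_nq_n}}{p_n+q_n}\,d\sigma .
\]
Furthermore:

(1) $\mu$ and $\nu$ are singular on a Borel set $A$ if and only if $\sum W_n=\infty$ at $\sigma$-almost every point of $A$.

(2) $\mu\ll\nu$ if and only if $\displaystyle\lim_{N\to\infty}\int\prod_{n>N}\sqrt{1-W_n}\,d\sigma_N=1$.
\end{thm}

\begin{proof}
Fix a continuous $\varphi\geq0$ and let $L=\int\varphi D\,d\sigma$.

The Riesz products $P_N\sigma^{>N}$ and $Q_N\sigma^{>N}$ tend weakly to $\mu$ and $\nu$. By \eqref{eq:basic} their geometric mean is
\[
\sqrt{P_NQ_N}\,\sigma^{>N}=D_N\sigma\geq D\sigma .
\]
Upper semicontinuity gives $\int\varphi\,d\sqrt{\mu\nu}\geq L$.

For the opposite inequality let
\[
I_N=\int\varphi\sqrt{P_NQ_N}\,d\mu^{>N},\qquad J_N=\int\varphi\sqrt{P_NQ_N}\,d\nu^{>N}.
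\]
Take $g=\sqrt{(Q_N+\eta)/(P_N+\eta)}$ in \eqref{eq:var} and let $\eta\to0$. This gives
\[
\int\varphi\,d\sqrt{\mu\nu}\leq\tfrac12(I_N+J_N).
\]
For $M\leq N$ we have $\sqrt{P_NQ_N}\leq D_MR_N$. The function $D_M$ is continuous, and both $R_N\mu^{>N}$ and $R_N\nu^{>N}$ tend weakly to $\sigma$. So $\limsup I_N$ and $\limsup J_N$ are at most $\int\varphi D_M\,d\sigma$ for every $M$, and hence at most $L$. This proves the formula. It also shows that $I_N\to L$ and $J_N\to L$.

The set on which some $W_n$ equals $1$ is countable. Outside it, $D=0$ exactly when $\sum W_n=\infty$. This proves (1).

By the formula, the integral in (2) equals $\rho(\mu,\nu_N)$. If it tends to $1$, then $\mu$ is a norm limit of measures equivalent to $\nu$, so $\mu\ll\nu$. Conversely, suppose that $\mu\ll\nu$. The functions $\sqrt{P_N/Q_N}$ have norm $1$ in $L^2(\nu)$, and
\[
\int\varphi\sqrt{P_N/Q_N}\,d\nu=J_N\longrightarrow\int\varphi\sqrt{d\mu/d\nu}\,d\nu
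\]
for every continuous $\varphi\geq0$. So they converge weakly to $\sqrt{d\mu/d\nu}$. The limit also has norm $1$, so the convergence is strong. Thus $\nu_N\to\mu$ in norm.
\end{proof}

We will use the following local form of (2).

\begin{lem}\label{lem:local}
Let $\varphi\geq0$ be continuous. If $\sum_{n>N}\int\varphi W_n\,d\sigma_N\to0$ as $N\to\infty$, then $\varphi\mu\ll\nu$.
\end{lem}

\begin{proof}
Let $\mu_s$ be the singular part of $\mu$ with respect to $\nu$, or equivalently with respect to $\nu_N$. Then $\mu_s\leq\mu+\nu_N-2\sqrt{\mu\nu_N}$. By Theorem \ref{thm:formula},
\[
\sqrt{\mu\nu_N}=\prod_{n>N}\sqrt{1-W_n}\;\sigma_N ,
\]
and the product is at least $1-\sum_{n>N}W_n$. Therefore
\[
\int\varphi\,d\mu_s\leq\int\varphi\,d(\mu+\nu_N-2\sigma_N)+2\sum_{n>N}\int\varphi W_n\,d\sigma_N .
\]
The right side tends to $0$, because $\nu_N$ and $\sigma_N$ tend weakly to $\mu$.
\end{proof}

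\section{Polynomially lacunary Riesz products are equivalent or singular}

\begin{thm}\label{thm:dichotomy}
Assume one of the following two conditions, and define $m_n$ accordingly.

(1) $\sum(\lambda_n/\lambda_{n+1})^{3j+3}<\infty$ for some integer $j\geq0$, and
\[
m_n=\int f_n\,r_{n+1}\cdots r_{n+j}.
\]

(2) $\lambda_n$ divides $\lambda_{n+1}$ for every $n$, and $m_n=\int f_n\,d\sigma^{>n}$.

Then $\mu$ and $\nu$ are equivalent if $\sum m_n<\infty$, and singular if $\sum m_n=\infty$. In particular, if $\sum(\lambda_n/\lambda_{n+1})^3<\infty$, then they are equivalent or singular according as \eqref{eq:K} converges or diverges.
\end{thm}

The proof takes three lemmas. The first says that a polynomial with few terms is rarely small. Removing the extreme frequency by differentiation is a device from Nazarov's proof of the Tur\'an lemma \cite{Naz}.

\begin{lem}\label{lem:small}
For every $T\in\NN$ and $\eta>0$ there is $c>0$ with the following property. If $\tau$ is a Riesz product and $h$ is a polynomial with at most $T$ non-zero coefficients and $\int h=1$, then $\tau(|h|<c)<\eta$.
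\end{lem}

\begin{proof}
We use induction on $T$. The case $h=1$ is trivial. Otherwise let $\xi$ be a frequency of $h$ of largest modulus, and put $M=|\xi|$. The polynomial
\[
\tilde h=h-\frac{h'}{2\pi i\xi}
\]
has at most $T-1$ terms, and its integral is $1$. Constants in this proof depend only on $T$.

Divide $\TT$ into $M$ arcs of length $1/M$, and let $x_0$ be the centre of one of them. The entire function $H(z)=h(x_0+z/M)$ solves an equation
\[
\prod_{l=1}^T\Bigl(\frac d{dz}-2\pi it_l\Bigr)H=0,\qquad t_l\in[-1,1].
\]
The solutions of all these equations with $\sum_{l<T}|H^{(l)}(0)|=1$ form a compact family of entire functions which does not contain $0$. By compactness and Hurwitz's theorem, there are at most $C$ points $z_i$ such that
\[
|H'(z)/H(z)|\leq C+\sum_i|z-z_i|^{-1}\qquad(|z|\leq1/2).
\]
So for $0<\delta<1$ we have $|\tilde h|\leq C|h|/\delta$ outside a set $Z$ whose intersection with each arc is covered by at most $C$ intervals of length $2\delta/M$.

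We estimate $\tau(Z)$. Let $k$ be the number of $\lambda_n\leq M$, and $k'$ the number of $\lambda_n\leq M/\delta$. Then $k'-k\leq1+\log_3(1/\delta)$. If $S$ is the product of the first $k$ factors of $\tau$, then
\[
\tau\leq2^{k'-k}S\,\tau^{>k'} .
\]
Applying \eqref{eq:gap} to a Fej\'er kernel shows that $\tau^{>k'}$ gives mass at most $C\delta/M$ to every interval of length $2\delta/M$. Since $\deg S\leq3M/2$, Bernstein's inequality bounds the sum of the maxima of $S$ over the $M$ arcs by $M\int S+\int|S'|\leq CM$. Hence
\[
\tau(Z)\leq C\delta^{\,1-\log_32}.
\]
Choose $\delta$ so that this is less than $\eta/2$, and apply the induction hypothesis to $\tilde h$ with $\eta/2$.
\end{proof}

\begin{lem}\label{lem:means}
Under either condition of Theorem \ref{thm:dichotomy} there are an integer $T$, a summable sequence $\epsilon_n\geq0$, and polynomials $h_n\geq0$ with at most $T$ terms and $\int h_n=m_n$, such that the following hold.

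(i) For all large $n$ and every polynomial $G\geq0$ of degree at most $2\lambda_n/3$,
\[
\int Gf_n\,d\sigma^{>n}\leq C(m_n+\epsilon_n)\int G .
\]

(ii) For every fixed polynomial $\varphi\geq0$, as $n\to\infty$,
\[
\int\varphi W_n\,d\sigma=\int\varphi h_n\,d\sigma+o(m_n)+O(\epsilon_n).
\]
\end{lem}

\begin{proof}
Under condition (2) the measure $f_n\sigma^{>n}$ is invariant under translation by $1/\lambda_n$. So $\int Gf_n\,d\sigma^{>n}=m_n\int G$ whenever $\deg G<\lambda_n$. Take $h_n=m_n$ and $\epsilon_n=0$. For (ii) use $G=\varphi R_{n-1}$ and \eqref{eq:gap}.

Now assume condition (1). Constants may depend on $j$. The sequence $\epsilon_n=(\lambda_n/\lambda_{n+j+1})^3$ is summable by the inequality of the arithmetic and geometric means. By Proposition \ref{prop:smooth} and Theorem \ref{ext:approx}(ii), there are polynomials $U^-\leq F_n\leq U^+$ of degree at most $\lambda_{n+j+1}/(3\lambda_n)$ with $\int(U^+-U^-)\leq C\epsilon_n$. Put
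\[
\Pi_n=r_{n+1}\cdots r_{n+j},\qquad B_n=f_n\Pi_n .
\]

Let $G$ be as in (i). Since $\lambda_{n+1}/\lambda_n\to\infty$, for large $n$ the polynomials $G(x)U^\pm(\lambda_nx)\Pi_n(x)$ have degree less than $\lambda_{n+j+1}$. By \eqref{eq:gap}, both $\int GB_n\,d\sigma^{>n+j}$ and $\int GB_n$ lie between the Lebesgue integrals of these two polynomials. Those integrals differ by at most
\[
2^j\int G(x)\,(U^+-U^-)(\lambda_nx)\,dx=2^j\int G\int(U^+-U^-).
\]
Therefore
\begin{equation}\label{eq:trunc}
\int Gf_n\,d\sigma^{>n}=\int GB_n+O\Bigl(\epsilon_n\int G\Bigr).
\end{equation}
The spectrum of $B_n$ lies in at most $3^j$ cosets of $\lambda_n\ZZ$, so it has at most $2\cdot3^j$ points in $(-\lambda_n,\lambda_n)$. Also $|\widehat{B_n}|\leq m_n$ and $|\widehat G|\leq\int G$, because both functions are non-negative. Now (i) follows from \eqref{eq:trunc} and Parseval's formula.

Define
\[
h_n(x)=\sum_{|\xi|<\lambda_n/2}\Bigl(1-\frac{2|\xi|}{\lambda_n}\Bigr)\widehat{B_n}(\xi)e(\xi x).
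\]
The multiplier is positive definite, so $h_n\geq0$. This polynomial has at most $3^j$ terms, and its integral is $m_n$. For $G=\varphi R_{n-1}$ we have $\deg G=o(\lambda_n)$, and so $\int GB_n=\int Gh_n+o(m_n)$. For large $n$, \eqref{eq:gap} gives $\int Gh_n=\int\varphi h_n\,d\sigma$. Together with \eqref{eq:trunc} this is (ii).
\end{proof}

Fix $n_0$ such that (i) holds for $n\geq n_0$, and write $m_n'=m_n+\epsilon_n$.

\begin{lem}\label{lem:second}
For $n_0\leq k<l$ we have
\[
\int W_k\,d\sigma\leq Cm_k',\qquad\int W_kW_l\,d\sigma\leq Cm_l'\Bigl(m_k'+\frac{\lambda_k}{\lambda_l}\Bigr).
\]
\end{lem}

\begin{proof}
The first bound is Lemma \ref{lem:means}(i) with $G=R_{k-1}$. By Proposition \ref{prop:smooth} and Theorem \ref{ext:approx}(i), there is a polynomial $U$ of degree at most $\lambda_l/(6\lambda_k)$ with $F_k\leq U\leq F_k+C\lambda_k/\lambda_l$. Let
\[
G(x)=U(\lambda_kx)\prod_{i<l,\ i\neq k}r_i(x).
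\]
Then $G\geq0$ and $\deg G\leq2\lambda_l/3$, so
\[
\int W_kW_l\,d\sigma\leq\int Gf_l\,d\sigma^{>l}\leq Cm_l'\int G .
\]
By \eqref{eq:gap},
\[
\int G=\int G\,d\sigma^{>l-1}\leq\int W_k\,d\sigma+C\lambda_k/\lambda_l.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Suppose that $\sum m_n<\infty$. For $n>N\geq n_0$, Lemma \ref{lem:means}(i) with $G=P_Nr_{N+1}\cdots r_{n-1}$ gives $\int W_n\,d\sigma_N\leq Cm_n'$. By Lemma \ref{lem:local}, $\mu\ll\nu$. By symmetry, $\nu\ll\mu$.

Suppose that $\sum m_n=\infty$, and put
\[
S_N=\sum_{n=n_0}^NW_n,\qquad M_N=\sum_{n=n_0}^Nm_n .
\]
Lemma \ref{lem:second} and $W_n^2\leq W_n$ give $\|S_N\|_{L^2(\sigma)}\leq CM_N$ for large $N$.

If $\mu$ and $\nu$ are not singular, then by Theorem \ref{thm:formula} there is a set $A$ with $\sigma(A)>0$ on which $\sum W_n$ is bounded. By Lemma \ref{lem:small} there is $c_A>0$ such that $\int_Ah_n\,d\sigma\geq c_Am_n$ for all $n$. We also have $h_n\leq Tm_n$.

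Choose a polynomial $\varphi\geq0$ with $\|\varphi-1_A\|_{L^2(\sigma)}\leq\eta$. By Lemma \ref{lem:means}(ii),
\begin{align*}
\int_AS_N\,d\sigma&\geq\int\varphi S_N\,d\sigma-C\eta M_N\\
&=\sum_{n=n_0}^N\int\varphi h_n\,d\sigma-C\eta M_N+o(M_N)\\
&\geq\bigl(c_A-T\eta-C\eta+o(1)\bigr)M_N .
\end{align*}
For small $\eta$ this tends to infinity, which contradicts the choice of $A$.

The last assertion of the theorem is the case $j=0$.
\end{proof}

\section{Riesz products which are neither equivalent nor singular}

Fix disjoint open sets $U,V\subset\TT$, with $U$ non-empty. Fix also a non-decreasing function $\psi:\NN\to[3,\infty)$ such that
\begin{equation}\label{eq:slow}
\sum_n\psi(n)^{-s}=\infty\qquad\text{for every }s>0 .
\end{equation}
Then for every $\epsilon>0$ we have $\psi(n)\leq n^\epsilon$ for infinitely many $n$.

The two products are built from blocks of factors. Within a block they differ only in the first factor, and the difference is felt mainly near the zeros of that factor. The other factors put much or little mass near these zeros, depending on the position in $\TT$.

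For $0<\delta\leq1/8$ let
\[
p(\theta)=1-\cos2\pi\theta,\qquad q(\theta)=1-(1-\delta^2)\cos2\pi\theta,
\]
and let $r=(p+q)/2$ and $F=(p-q)^2/(4r)$. For $|\theta|\leq1/2$, $r(\theta)$ is comparable with $\delta^2+\theta^2$. Hence
\begin{equation}\label{eq:F}
F(\theta)\leq\frac{C\delta^4}{\delta^2+\theta^2}\quad(|\theta|\leq\tfrac12),\qquad F(\theta)\geq c\delta^2\quad(|\theta|\leq\delta).
\end{equation}

Given $y\in\TT$ and integers $j\geq1$ and $Q\geq8$, take $\delta=Q^{-j}$ and put
\[
\Pi(x,\theta)=\prod_{i=1}^j\Bigl(1+\tfrac12\cos2\pi(x-y+Q^i\theta)\Bigr).
\]
A \textit{block} of shape $(y,j,Q)$ and base $\Lambda$ consists of the frequencies
\[
\Lambda,\quad Q\Lambda+1,\quad Q^2\Lambda+1,\quad\dots,\quad Q^j\Lambda+1 .
\]
It contributes $p(\Lambda x)\Pi(x,\Lambda x)$ to $\mu$ and $q(\Lambda x)\Pi(x,\Lambda x)$ to $\nu$. Its consecutive frequencies have ratio at least $Q/2$. Define
\[
h(x)=\int F(\theta)\Pi(x,\theta)\,d\theta,\qquad g(x)=\int\sqrt{p(\theta)q(\theta)}\,\Pi(x,\theta)\,d\theta .
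\]
For each $x$ we have $\int r(\theta)\Pi(x,\theta)\,d\theta=1$. So \eqref{eq:basic} gives $0\leq g\leq1-h/2$.

\begin{lem}\label{lem:block}
Let $v(x)=1+\frac12\cos2\pi(x-y)$. There are absolute constants $c_0,C_0>0$ such that for all $x$,
\[
c_0\,\delta^3v(x)^j\leq h(x)\leq C_0\,\delta^3v(x)^j .
\]
\end{lem}

\begin{proof}
Write $v=v(x)\geq1/2$. The $i$-th factor of $\Pi$ differs from $v$ by at most $2\pi Q^i|\theta|v$. Hence $\Pi\geq v^j/2$ for $|\theta|\leq\delta/20$, and the lower bound follows from \eqref{eq:F}.

For the same reason, if $|\theta|\leq Q^{-i}$ then the product of the first $i$ factors is at most $Cv^i$. So the range $|\theta|\leq\delta$ contributes at most $C\delta^3v^j$ to $h$.

Consider next the range $Q^{-i-1}<|\theta|\leq\min(Q^{-i},1/2)$, where $0\leq i<j$. The product of the last $j-i$ factors has period $Q^{-i-1}$ and mean $1$. Its integral against $\theta^{-2}$ over this range is therefore at most $CQ^{i+1}$. So this range contributes at most $C\delta^4(Qv)^{i+1}$. Since $Qv\geq4$, the sum over $i$ is at most $C\delta^4(Qv)^j=C\delta^3v^j$.
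\end{proof}

\subsection{The inductive definition of the frequencies and coefficients.}

Choose continuous functions $\chi_i:\TT\to[0,1]$, supported in $V$, such that the sets $\{\chi_i>0\}$ cover $V$. Choose continuous functions $\varphi_k:\TT\to[0,1]$, points $y_k$ and numbers $0<\ell_k<1/4$ such that:
\begin{itemize}
\item $\varphi_k$ is supported in $[y_k-\ell_k,y_k+\ell_k]$, and $(y_k-2\ell_k,y_k+2\ell_k)\subset U$;
\item the sets $\{\varphi_k>0\}$ cover $U$;
\item each function occurs infinitely often in the sequence $(\varphi_k)$.
\end{itemize}
Put
\[
\alpha_k=1+\tfrac12\cos2\pi\ell_k,\qquad\beta_k=1+\tfrac12\cos4\pi\ell_k .
\]
Then $\alpha_k>\max(1,\beta_k)$.

Stage $k$ consists of $N_k$ blocks of one shape $(y_k,j_k,Q_k)$. We write $\delta_k,h_k,g_k$ for the corresponding $\delta,h,g$.

\medskip
\underline{Choice of $j_k$ and $N_k$}: We will take
\[
N_k=\bigl\lceil2/(c_0\delta_k^3\alpha_k^{j_k})\bigr\rceil .
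\]
On the support of $\varphi_k$ we have $v\geq\alpha_k$, and on $V$ we have $v\leq\beta_k$. By Lemma \ref{lem:block}, whatever the value of $Q_k\geq8$,
\begin{equation}\label{eq:onU}
g_k^{N_k}\leq e^{-1}\quad\text{on the support of }\varphi_k,
\end{equation}
and $N_kh_k\leq C(\beta_k/\alpha_k)^{j_k}+C2^{-j_k}$ on $V$. So we can choose $j_k$, independently of $Q_k$, such that
\begin{equation}\label{eq:onV}
N_kh_k\leq2^{-k}\quad\text{on }V,\qquad N_k\delta_k^3\leq2^{-k}.
\end{equation}

\medskip
\underline{Choice of $Q_k$}: Take a large $n$ with $\psi(n)\leq n^{1/(10j_k)}$, and set
\[
Q_k=\max\bigl(8,\lceil2n^{1/(10j_k)}\rceil\bigr).
\]
Stage $k$ has $(j_k+1)N_k=O(n^{3/10})$ frequencies, with a constant that does not depend on $n$. If $n$ is large enough, then all indices up to the end of this stage are at most $n$. For all of them $\psi\leq Q_k/2$.

\medskip
\underline{Choice of the bases}: Number all blocks consecutively by $t=1,2,\dots$. Let $n_t$ and $n_t^*$ be the first and last indices of block $t$. Put $E_0=1$ and
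\[
E_t=\prod_{n\leq n_t^*}\sqrt{p_nq_n}.
\]
We use two elementary facts.
\begin{itemize}
\item For $\Phi\in C(\TT^2)$, we have $\int\Phi(x,\Lambda x)\,dx\to\iint\Phi$ as $\Lambda\to\infty$.
\item For $\Phi\in C(\TT)$, we have $\int\Phi\,d\tau\to\int\Phi$ as $\Lambda\to\infty$, uniformly over the probability measures $\tau$ with no Fourier coefficients in $0<|\xi|<\Lambda$.
\end{itemize}

Suppose that block $t$ belongs to stage $k$ and is followed by $w$ further blocks of that stage. Its base $\Lambda_t$ is chosen so large that it is at least $\psi(n_t)$ times the previous frequency, and that the following conditions hold.

(a) For every $i\leq t$ and every product $G=\prod_{n<n_t}s_n$ with $s_n\in\{p_n,q_n,r_n\}$,
\[
\int\chi_i(x)G(x)F(\Lambda_tx)\Pi(x,\Lambda_tx)\,dx\leq\int\chi_iGh_k+2^{-t}.
\]

(b) $\displaystyle\int\varphi_kg_k^{w}E_t\leq\int\varphi_kg_k^{w+1}E_{t-1}+2^{-t}$.

(c) If $t>1$, consider the left sides of (a) for block $t-1$, and the integrals $\int\varphi_iE_{t-1}$ with $i\leq t$. Each of them changes by at most $2^{-t}$ when Lebesgue measure is replaced by a probability measure with no Fourier coefficients in $0<|\xi|<\Lambda_t$.

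These are finitely many conditions. The first fact gives (a) and (b), and the second gives (c). This completes the construction.

\begin{thm}\label{thm:example}
The frequencies satisfy $\lambda_{n+1}/\lambda_n\geq\psi(n)$ for every $n$. The Riesz products $\mu$ and $\nu$ are singular on $U$ and equivalent on $V$, and the series \eqref{eq:K} converges.
\end{thm}

\begin{proof}
The bound on the ratios holds by the choice of $Q_k$ and $\Lambda_t$. By \eqref{eq:F}, each block of stage $k$ contributes at most $C\delta_k^3$ to \eqref{eq:K}. So this series converges by \eqref{eq:onV}.

\textit{Singularity on $U$.} Let $\varphi$ be one of the functions $\varphi_k$, and let $L=\int\varphi\,d\sqrt{\mu\nu}$. By (c) and Theorem \ref{thm:formula},
\[
\int\varphi E_t=\int\varphi E_t\,d\sigma^{>n_t^*}+o(1)=\int\varphi D_{n_t^*}\,d\sigma+o(1)\longrightarrow L .
\]
Suppose that $\varphi_k=\varphi$, and that stage $k$ consists of the blocks $t+1,\dots,t+N_k$. Adding the inequalities (b) and using \eqref{eq:onU}, we get
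\[
\int\varphi E_{t+N_k}\leq\int\varphi g_k^{N_k}E_t+2^{-t}\leq e^{-1}\int\varphi E_t+2^{-t}.
\]
This happens for infinitely many $k$, so $L\leq L/e$ and $L=0$. Hence $\sqrt{\mu\nu}(U)=0$.

\textit{Equivalence on $V$.} Fix $i$. We have $W_n=0$ unless $n=n_t$ for some $t$. Let $t\geq i$ be a block of stage $k$, and let $N<n_t$. Apply (a) to $G=P_Nr_{N+1}\cdots r_{n_t-1}$, which has integral $1$, and then apply (c) for block $t+1$. This gives
\[
\int\chi_iW_{n_t}\,d\sigma_N\leq\sup_Vh_k+2^{1-t}.
\]
The right side does not depend on $N$, and by \eqref{eq:onV} it is summable over $t$. Lemma \ref{lem:local} gives $\chi_i\mu\ll\nu$. The same argument with the roles of $\mu$ and $\nu$ exchanged gives $\chi_i\nu\ll\mu$.
\end{proof}

Take for $U$ and $V$ the two open halves of the circle. Since Riesz products have full support, $\mu$ and $\nu$ are not singular, and neither is absolutely continuous with respect to the other. Together with Theorem \ref{thm:dichotomy} this gives the exact threshold.

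\begin{cor}\label{cor:threshold}
Let $\psi:\NN\to[3,\infty)$ be non-decreasing. The following are equivalent.

(i) Whenever $\lambda_{n+1}/\lambda_n\geq\psi(n)$ for all $n$, any two Riesz products with frequencies $(\lambda_n)$ are either equivalent or singular.

(ii) $\sum\psi(n)^{-s}<\infty$ for some $s>0$.
\end{cor}

Theorem \ref{thm:example} shows that convergence of \eqref{eq:K} is not sufficient for equivalence. Our last example shows that it is not necessary either, and that the exponent $3$ in Theorem \ref{thm:dichotomy} is sharp.

\subsection{An example with divisible frequencies.}

\begin{thm}\label{thm:sharp}
Suppose that the ratios $d_n=\lambda_{n+1}/\lambda_n\geq3$ are integers and that $\sum d_n^{-3}=\infty$. Then there are equivalent Riesz products with these frequencies for which \eqref{eq:K} diverges.
\end{thm}

\begin{proof}
Let $A$ be the set of even integers or the set of odd integers, chosen so that $\sum_{n\in A}d_n^{-3}=\infty$. For $n\in A$ put
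\[
t_n=\frac13\Bigl(1+\sum_{k\in A,\ k\leq n}d_k^{-3}\Bigr)^{-1/3},\qquad\delta_n=\frac{t_n}{d_n}.
\]
By the Abel--Dini theorem, $\sum_At_n^3d_n^{-3}=\infty$ and $\sum_At_n^4d_n^{-3}<\infty$. Set $a_n=-1$ for all $n$. Set $b_n=-(1-\delta_n^2)$ for $n\in A$, and $b_n=-1$ otherwise. By \eqref{eq:F}, $\int f_n\geq c\delta_n^3$ for $n\in A$, so \eqref{eq:K} diverges.

For $n\notin A$ we have $m_n=0$. For $n\in A$ we have $n+1\notin A$, and so
\[
m_n=\int F_n(\theta)\,(1-\cos2\pi d_n\theta)\,d\tau(\theta),
\]
where $\tau$ is the image of $\sigma^{>n+1}$ under $x\mapsto\lambda_nx$. The measure $\tau$ is invariant under translation by $1/d_n$, so it gives mass $1/d_n$ to every arc of that length. By \eqref{eq:F} the integrand is at most $C\delta_n^4\min(d_n^2,\theta^{-2})$. Hence
\[
m_n\leq C\delta_n^4d_n=Ct_n^4d_n^{-3}.
\]
By Theorem \ref{thm:dichotomy}(2), the two products are equivalent.
\end{proof}

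\begin{rem*}
Multiply $a_n$ and $b_n$ by the same factor $e(\omega_n)$, where the $\omega_n$ are independent and uniform on $\TT$. By Theorem \ref{thm:formula}, the expected Hellinger integral is at most $\prod_n\int\sqrt{p_nq_n}$. This vanishes when \eqref{eq:K} diverges, in agreement with \cite{KS,Fan}. So the equivalent pair of Theorem \ref{thm:sharp} becomes singular after almost every such rotation. Even for $\lambda_n=3^n$, therefore, equivalence is not determined by the moduli $|a_n|$, $|b_n|$ and $|a_n-b_n|$.
\end{rem*}

\end{document}
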